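# Embedded minimal hypersurfaces with an isolated flat singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $m\ge2$ we construct a smooth metric on a ball in $\mathbb R^{m+1}$ and a stationary integral varifold that is a smooth *embedded* hypersurface away from the centre, has a planar tangent cone at the centre, and has infinite topology in every neighbourhood of it. This answers the embeddedness question of De Lellis, Hirsch, Lihn and Spolaor. For $m=2$ it shows that the Gulliver–Lawson isolated singularity conjecture fails for smooth Riemannian metrics. The construction also gives minimal surfaces in three-manifolds whose singular sets are Cantor sets.

## 1. Introduction

Allard [1] proved that the regular set of a stationary integral $m$-varifold is dense in its support. Recent preprints of OpenAI [14, 15] show that, in Euclidean space, the singular set has dimension at most $m-1$, as conjectured in [2]. Such bounds do not say what can happen at a single singular point with a planar tangent cone. In particular, they do not say whether topology can accumulate there.

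De Lellis, Hirsch and Spolaor [3] showed that it can for $C^{1,\alpha}$ metrics. De Lellis, Hirsch, Lihn and Spolaor [4] obtained $C^\infty$ metrics for $m\ge3$, with a tangent plane of multiplicity two, and announced an example with $m=2$ and multiplicity three. Their hypersurfaces are immersed, with self-intersections accumulating at the singular point. They ask whether such examples can be embedded outside the point, and whether the metric can be analytic.

For $m=2$ the first question is a classical one. The *isolated singularity conjecture* of Gulliver and Lawson (see [5, 11]) asserts that a properly embedded minimal surface in a punctured ball of $\mathbb R^3$ extends smoothly across the puncture. Removability is known for stable surfaces [5, 10], and when the second fundamental form is $O(1/\mathrm{dist})$ [12]. The theorems of [10, 12] hold in every smooth Riemannian three-manifold. We show that in this generality some extra hypothesis is necessary.

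**Theorem 1.** *For every $m\ge2$ there are a ball $U\subset\mathbb R^{m+1}$ centred at $0$, a $C^\infty$ metric $g$ on $U$ that is Euclidean to infinite order at $0$, and a smooth, properly embedded $g$-minimal hypersurface $\Sigma\subset U\setminus\{0\}$ with the following properties.*

1. *The multiplicity-one varifold $|\Sigma|$ has finite mass and is stationary in $(U,g)$.*
2. *Its unique tangent cone at $0$ is a hyperplane with multiplicity $12$.*
3. *For every neighbourhood $U'$ of $0$, the space $H_1(\Sigma\cap U';\mathbb Z_2)$ is infinite-dimensional. If $m=2$, then $\Sigma\cap U'$ has infinite genus.*

We prove a more general statement. Put $(p,q)=(m/2,m/2)$ for even $m$ and $(p,q)=(2,m-2)$ for odd $m$. For $y=(y',y'')\in\mathbb R^p\times\mathbb R^q$ set
$$a=|y'|,\qquad b=|y''|,\qquad Q=\frac{a^2}{p}-\frac{b^2}{q},\qquad Z=\{Q=0\}.$$

**Theorem 2.** *Let $K\subset[0,\infty)$ be a closed set that contains $0$ but no interval $[0,\delta]$ with $\delta>0$. Let $S_K=\{(y,0):y\in Z,\ |y|\in K\}$. Then Theorem 1 holds with $\Sigma$ properly embedded in $U\setminus S_K$, and the singular set of $|\Sigma|$ is exactly $S_K\cap U$.*

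Theorem 1 is the case $K=\{0\}$. For $m=2$ the set $S_K$ consists of four copies of $K$. Thus the singular set of a stationary surface in a smooth three-manifold can have any Hausdorff dimension in $[0,1]$, and can be a Cantor set of positive length. Prescribed singular sets in smooth metrics were previously constructed by Simon [16] for hypersurfaces of dimension at least eight, and by Liu [8] in higher codimension.

Our metrics are not analytic, so the Euclidean conjecture is not settled here. We also do not obtain an embedded example of multiplicity two.

**Outline.** Symmetry reduces the problem to surfaces in a three-manifold. We start from twelve minimal graphs tangent at the origin and want to replace their intersection curves by Scherk towers. The obstacle is a conservation law, (3.5) below, which prevents the period of a tower from shrinking to zero along a curve. We therefore break all the intersection curves into compact pieces first.

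A *switch*, made of four trinoids and two catenoids, makes two of the curves turn back. Repeated switches break six of the $66$ curves into closed loops. Towers along those loops then cut the other sixty. The remaining self-intersections have compact components and can be removed. Every step costs an arbitrarily small smooth change of the metric.

## 2. Three local operations

The first variation of area under a normal velocity $\xi$ is $\int H\xi$. The Jacobi operator is $L$, so $H$ has linearization $-L$.

A *minimal pair* $(X,g)$ on an open set $N\subset\mathbb R^3$ consists of a smooth metric $g$ and a proper $g$-minimal immersion $X$ of a surface with no compact components. Let $D(X)\subset N$ be the set of points with more than one preimage. A point is *bad* if it has at least three preimages, or two with the same tangent plane. We say that $X$ is in *general position* if every bad point is a triple point with independent normals. In that case $D(X)$ is a union of immersed *double curves*, which continue straight through triple points.

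A modification can be made by a *small surgery at a compact set $E$* if the following holds. For every neighbourhood $O$ of $E$, every $k$ and every $\delta>0$, it is realized by a minimal pair $(X',g')$ that agrees with $(X,g)$ outside a compact subset of $O$ and satisfies
$$\|g'-g\|_{C^k}<\delta,\qquad \mathbf d(X',X)<\delta .$$
Here $\mathbf d$ is the bounded-Lipschitz distance between the associated Euclidean varifolds.

### Correcting the metric

The first lemma plays the role of [4, Lemma 3.3], but allows several crossing sheets and needs no symmetry.

**Lemma 2.1.** (a) *Let $\Sigma_i=\{f_i=0\}$ be finitely many hypersurfaces in a Riemannian $(m+1)$-manifold, with $df_i\ne0$ on $\Sigma_i$. Let $H_i$ be the mean curvature for the normal $\nabla f_i/|\nabla f_i|$, and put*
$$P_i=\prod_{j\ne i}f_j,\qquad W_i=|\nabla^{\Sigma_i}P_i|^2+mP_i^2 .$$
*Suppose that smooth functions $\phi_i$ satisfy $\phi_i|\nabla f_i|W_i=-2H_i$ on $\Sigma_i$. Then every $\Sigma_i$ is minimal for*
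$$g'=g+\sum_i\phi_if_i\,(dP_i^2+P_i^2g),\tag{2.1}$$
*wherever this tensor is positive definite.*

(b) *Let $(X,g)$ be a minimal pair and $E$ a compact set without bad points. Suppose that $X_n\to X$ in $C^{k+3}$ and that the mean curvature of $X_n$ is supported over $E$. Then, for large $n$, $X_n$ is minimal for a smooth metric $g_n$, where $g_n\to g$ in $C^k$ and $g_n=g$ outside any given neighbourhood of $E$.*

*Proof.* Let $X_\tau$ be a variation of $\Sigma_i$ with normal velocity $\xi$. For $j\neq i$ the function $P_j\circ X_\tau$ is $O(\tau)$ in $C^1$. Hence
$$X_\tau^*(g'-g)=\tau\,\xi\,\phi_i|\nabla f_i|\,X_0^*(dP_i^2+P_i^2g)+O(\tau^2).$$
The first variation of $g'$-area is therefore $\int(H_i+\frac12\phi_i|\nabla f_i|W_i)\xi$. This proves (a).

For (b), cover $E$ by small balls, each containing at most one sheet or two transverse sheets. On these balls the $W_i$ have a uniform positive lower bound. The effect of (2.1) on the first variation is linear, so the local corrections can be added using a partition of unity. ∎

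### Inserting a complete minimal surface

A *model* is a complete two-sided minimal immersion $T$ in $\mathbb R^3$, possibly disconnected, with finite total curvature and embedded ends, that has no nonzero Jacobi field of size $O(r^{-3/2})$ at infinity. The next lemma is a standard weighted gluing argument; compare [4, Proposition 4.1].

**Lemma 2.2.** *Let $o$ be an isolated bad point of $(X,g)$, with sheets $D_1,\dots,D_n$ through it. Let $T\subset T_oN$ be a model with $n$ ends, the $j$-th parallel to $\Pi_j=T_oD_j$. For every small $\rho$ there are minimal pairs $(X_\epsilon,g_\epsilon)$, equal to $(X,g)$ outside $B_\rho(o)$, in which the discs $D_j$ are replaced by a truncated copy of $T$. As $\epsilon\to0$:*

1. *$g_\epsilon\to g$ smoothly and $g_\epsilon=g$ near $o$. Also $X_\epsilon\to X$ as varifolds, and smoothly away from $o$.*
2. *In normal coordinates, $\epsilon^{-1}X_\epsilon\to T$ smoothly on compact sets.*
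3. *For large fixed $R$, each end is embedded outside $B_{R\epsilon}$. Two ends with $\Pi_i\ne\Pi_j$ meet there transversally, in two arcs from $\partial B_{R\epsilon}$ to $\partial B_\rho$ that are close to the two rays of $\Pi_i\cap\Pi_j$.*

*If one point of nonzero curvature is marked on each component of $T$, we can arrange that $\epsilon^{-1}X_\epsilon$ and $T$ have the same position and tangent plane at the marked points.*

*Proof.* Dilate normal coordinates by $1/\epsilon$. The metric is then Euclidean up to $O(\epsilon r)$. Over $\Pi_j$, the dilated disc is the graph of a function $d_j=O(\epsilon r^2)$, and the end of $T$ is the graph of a function $e_j=O(\log r)$. These bounds also hold for scaled derivatives.

On $T\cap\{r\le2\rho/\epsilon\}$, define an approximate solution by adding $d_j$ to $e_j$, cutting $d_j$ off in a fixed distant annulus. Its mean curvature is $O(\epsilon)$ on compact sets.

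Rescale an annulus of radius $r$ to unit size. There the mean curvature depends smoothly on two arguments. The first is the pair (metric, $d_j$), which is within $O(\epsilon r)$ of (Euclidean, $0$). The second is $e_j$, which now has size $O(r^{-1}\log r)$. The mean curvature vanishes when either argument is replaced by its trivial value, so it is bounded by the product of these sizes. Undoing the rescaling gives $H=O(\epsilon r^{-1}\log r)$.

Let $C^{k,1/2}_\delta$ be the weighted Hölder space with growth $r^\delta$. The operator $L:C^{2,1/2}_{3/2}(T)\to C^{0,1/2}_{-1/2}(T)$ is Fredholm, and its cokernel consists of the Jacobi fields of size $O(r^{-3/2})$; see [9]. It therefore has a bounded right inverse. At a point of nonzero curvature, the translation Jacobi fields realize every $1$-jet. So we may choose the right inverse to take values in functions whose $1$-jets vanish at the marked points.

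Deform the approximate solution along a transverse field that is constant on each end, and let $v$ be the normal component of the deformation. The error $H$ has norm $O(\epsilon)$ in $C^{0,1/2}_{-1/2}$. On a ball $\|v\|\le C\epsilon$, the linearized mean curvature differs from $-L$ by $O(\rho+\epsilon^{1/2})$ in operator norm. Compose the right inverse with a uniformly bounded extension operator from the truncated surface. For small $\rho$, the contraction principle then gives a minimal immersion with $\|v\|\le C\epsilon$.

This proves 2. At the original scale, the ends converge to the $D_j$ away from $o$, smoothly by elliptic regularity. Outside $B_{R\epsilon}$ they are within $C(\rho+R^{-1}\log R+\epsilon^{1/2})$ of the planes $\Pi_j$ in the scale-invariant $C^1$ norm. This gives 3 and the varifold convergence. Finally, interpolate between the ends and the $D_j$ in $B_\rho\setminus B_{\rho/2}$, where $X$ has no bad points, and apply Lemma 2.1(b). ∎

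### General position

The following is a local version of White's generic transversality theorem [18].

**Lemma 2.3.** *Suppose that the bad points of $(X,g)$ in an open set $O$ form a compact set $E$. Then an arbitrarily $C^\infty$-small perturbation of $(X,g)$, compactly supported in $O$, is a minimal pair in general position in $O$.*

*Proof.* By unique continuation, two minimal sheets through a point either coincide near it or meet there in a set of measure zero. The points of $X^{-1}(E)$ where the first alternative occurs form an open and compact subset of the surface, which must be empty. Thus $X^{-1}(E)$ has measure zero. It has a smooth neighbourhood $\Omega$ of such small area that $-L$ is positive there with Dirichlet conditions.

Jacobi fields on $\overline\Omega$ take arbitrary values at any finite set of interior points. Otherwise a nontrivial combination of Green's functions with poles at these points would have zero Cauchy data on $\partial\Omega$, contradicting unique continuation.

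Consider the pairs, triples and quadruples of distinct points with a common image in $E$. They form a compact set, because $X$ is an immersion. Hence a single finite-dimensional space $\mathcal V$ of Jacobi fields takes arbitrary values on each of them. The implicit function theorem gives minimal immersions $X_v$ of $\Omega$, for small $v\in\mathcal V$, with first-order variation $v$.

Near these tuples, the maps
$$(v,P_1,\dots,P_n)\mapsto(X_v(P_1),\dots,X_v(P_n)),\qquad n=2,3,4,$$
are submersions. By parametric transversality, $X_v$ is in general position on a fixed neighbourhood of $E$ for almost every small $v$. Cut off the perturbation outside a smaller neighbourhood of $E$ and apply Lemma 2.1(b). ∎

## 3. Scherk towers along closed curves

Desingularization by Scherk surfaces goes back to Traizet [17] and Kapouleas [6]. A general theorem for a fixed metric, under nondegeneracy assumptions, is announced in [7]. Since we may perturb the metric, a formal solution is enough, and we need no such assumptions.

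**Proposition 3.1.** *Let $(X,g)$ be in general position near an embedded closed double curve $\gamma$.*

(a) *A small surgery at $\gamma$ replaces the two sheets crossing along $\gamma$ by one embedded surface, the* tower, *which contains a handle. At each triple point of $\gamma$, the third sheet is perturbed slightly in $C^1$ and is transverse to the tower. No bad points remain near $\gamma$.*

(b) *At a triple point, choose orthonormal coordinates $(s,y_1,y_2)$ in which the two sheets through $\gamma$ have tangent planes $y_2=\pm y_1\tan\alpha$. Suppose that the third tangent plane is $y_2=\mu y_1+\kappa s$, where*
$$|\mu|<\tan\alpha,\qquad \pi|\kappa|<2\sin\alpha\,\log\cot\alpha.\tag{3.1}$$
*Four double arcs on the third sheet issue from this point. After the surgery, the two with $s<0$ are joined to each other, and so are the two with $s>0$. Any other double curves created near the point are closed.*

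*Proof.* We ignore third sheets until Step 6.

**Step 1: the ansatz.** Choose tubular coordinates $(s,y)$ along $\gamma$ in which $g=ds^2+|dy|^2+O(|y|)$ and the sheets are exactly $y_2=\pm y_1\tan\alpha(s)$. For example, use the exponential map of a connection for which both sheets are totally geodesic.

Scherk's surface $S_\alpha\subset\mathbb R^2_Y\times(\mathbb R/2\pi\mathbb Z)_\psi$ is
$$\cos^2\!\alpha\,\cosh\frac{Y_1}{\cos\alpha}-\sin^2\!\alpha\,\cosh\frac{Y_2}{\sin\alpha}=\cos\psi.\tag{3.2}$$
It is embedded and minimal. Its Gauss map $n$ is a conformal diffeomorphism onto the sphere minus four points. It has four wings. Each is a graph over a half-plane, with coordinates $(r,\psi)$, of a function $w_0=\mathrm{const}+O(e^{-r})$, and the same decay holds for all derivatives.

Let $M$ be the bundle over $\gamma$ with fibres $S_{\alpha(s)}$. Going around $\gamma$ may change the $y_i$ by a signed permutation. If it interchanges them, we also replace $\alpha$ by $\frac\pi2-\alpha$ and $\psi$ by $\psi+\pi$, which preserves (3.2). Normal quantities on $M$ are understood as sections of its normal line bundle.

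Call a function on $M$ *rapid* if it and all its derivatives are $O(r^{-k})$ for every $k$. Let $\mathcal P_d$ consist of the smooth functions that, on each wing, equal a rapid function plus a polynomial in $r$ of degree at most $d$ whose coefficients depend only on $s$. Thus $\mathcal P_{-1}$ is the space of rapid functions.

Fix a vector field $V$ in the $(Y,\psi)$ directions that is transverse to the fibres and, on each wing, equals the unit normal of the half-plane. Consider finite sums
$$\ell=\ell_0(s)+\epsilon\ell_1(s)+\cdots,\quad \ell_0>0,\qquad v=\epsilon v_1+\epsilon^2v_2+\cdots,\quad v_j\in\mathcal P_j .$$
Displace $M$ by $vV$. On the wings, multiply the resulting height $w_0+v$ by $\chi(\epsilon\ell r)$, where $\chi$ is a fixed cutoff of small support that equals $1$ near $0$. Call the result $M_\epsilon$. Locally in $s$, define
$$\Sigma^c=\{(s,\epsilon\ell Y):(s,Y,\phi(s)+c)\in M_\epsilon\},\qquad \phi'=\frac1{\epsilon\ell},\quad c\in\mathbb R/2\pi\mathbb Z .$$
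These surfaces equal the original sheets outside a thin tube. We regard their rescaled mean curvatures $\mathcal H=\epsilon\ell H$ as a single function on $M$.

The physical derivatives $\epsilon\ell\,\partial_y$ and $\epsilon\ell\,\partial_s$ become
$$\partial_Y\qquad\text{and}\qquad\partial_\psi+\epsilon(\ell\,\partial_s-\ell'\,Y\!\cdot\partial_Y).\tag{3.3}$$
So $\mathcal H$ is smooth up to $\epsilon=0$, and it vanishes there whatever $\ell$ is. Moreover:

- Adding $\epsilon^jv_j$ to $v$ changes $\mathcal H$ by $-\epsilon^jL(v_j\,V\!\cdot n)+O(\epsilon^{j+1})$, where $L$ is the Jacobi operator of the fibre.
- Adding $\epsilon^j\ell_j$ to $\ell$ changes $\mathcal H$ by $O(\epsilon^{j+1})$.

On a wing put $\varrho=\epsilon\ell r$. Since $v_j\in\mathcal P_j$, dropping the rapid terms of $w_0+v$ leaves a smooth function of $(s,\varrho,\epsilon)$. The physical height is $\epsilon\ell\chi$ times this function. The original sheet is minimal, so the corresponding graph has mean curvature $\epsilon F(s,\varrho,\epsilon)$ with $F$ smooth. Restoring the rapid terms gives
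$$\mathcal H=\epsilon^2\ell\,F(s,\epsilon\ell r,\epsilon)+\mathcal R,\tag{3.4}$$
where $\mathcal R$ and its $\epsilon$-derivatives are rapid, uniformly in $\epsilon$. In particular, the coefficient of $\epsilon^j$ in $\mathcal H$ belongs to $\mathcal P_{j-2}$.

**Step 2: the linear equation.** The component $n_\psi$ of $n$ is a rapid Jacobi field. We claim:

*If $j\ge1$, $f\in\mathcal P_{j-2}$, and $\int f\,n_\psi=0$ on each fibre, then $Lu=f$ has a solution $u\in\mathcal P_j$.*

On a wing, $L=\partial_r^2+\partial_\psi^2+O(e^{-r})$. The constant-coefficient equation can be solved in $\mathcal P_j$ by Fourier series in $\psi$. Subtracting a cutoff of this solution reduces the claim to the case where $f$ and all its derivatives are $O(e^{-r/2})$. Orthogonality is preserved because $n_\psi$ is rapid.

Let $\chi_i$ be cutoffs to the four wings, and consider on one fibre
$$L:\ e^{-r/2}C^{2,1/2}\oplus\operatorname{span}\{\chi_i,\ r\chi_i\}\longrightarrow e^{-r/2}C^{0,1/2}.$$
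We show that its range is exactly $n_\psi^\perp$. By Green's formula, $\int L(r\chi_i)\,n$ is $2\pi$ times the limiting normal of the $i$-th wing. These normals span the $Y$-plane. So we may assume that $f$ is orthogonal to all three components of $n$.

The Gauss map transforms the equation into $(\Delta_{S^2}+2)u=\tilde f$, where $\tilde f\in L^{5/4}$ is orthogonal to the linear functions. This has a solution in $W^{2,5/4}$, which is bounded. Separation of variables then gives $u=\mathrm{const}+O(e^{-r/2})$ on each wing.

These Fredholm operators have constant corank, so locally they have right inverses on their ranges that depend smoothly on $s$. A partition of unity in $s$ and Schauder estimates prove the claim.

**Step 3: a conservation law.** The next identity is an instance of Whitham's conservation of wave action [19]. Let $\nu$ be the unit normal of $\Sigma^c$, and let $\xi$ be the normal velocity of the family $c\mapsto\Sigma^c$. For a test function $\eta(s)$, periodicity in $c$ gives
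$$0=\int_0^{2\pi}\frac d{dc}\int_{\Sigma^c}\eta\,dA\,dc=\int_0^{2\pi}\!\!\int_{\Sigma^c}\big(\eta H+\eta'\,ds(\nu)\big)\,\xi\,dA\,dc .$$
Write $\xi=-\epsilon\ell\,\omega$ and $dA\,dc=\epsilon\ell\,J\,dA_{S_\alpha}ds$. By (3.3), the functions $\omega$, $J$ and $ds(\nu)$ are smooth in $\epsilon$. At $\epsilon=0$ they equal $n_\psi$, $1$ and $n_\psi$.

The function $\omega$ and its $\epsilon$-derivatives are uniformly rapid, because the polynomial parts of the wings do not depend on $\psi$. The derivatives of the other factors grow at most polynomially. We obtain
$$\ell\int_{S_{\alpha(s)}}\mathcal H\,\omega J=\epsilon\,\partial_s\mathcal I,\qquad \mathcal I:=\ell^2\int_{S_{\alpha(s)}}ds(\nu)\,\omega J,\tag{3.5}$$
and both sides are smooth up to $\epsilon=0$.

**Step 4: solving to any order.** We arrange inductively that, as Taylor series in $\epsilon$,
$$\mathcal H=O(\epsilon^j),\qquad\mathcal I=1+O(\epsilon^j).\tag{3.6}$$
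For $j=1$, take $\ell_0=(\int n_\psi^2)^{-1/2}$.

Suppose that (3.6) holds for $j$. The right side of (3.5) is then $O(\epsilon^{j+1})$. Hence the coefficient of $\epsilon^j$ in $\mathcal H$ is orthogonal to $n_\psi$ on every fibre, and Step 2 gives a $v_j\in\mathcal P_j$ that removes it.

Next, adding $\epsilon^j\ell_j$ to $\ell$ changes $\mathcal I$ by $2\epsilon^j\ell_j/\ell_0+O(\epsilon^{j+1})$ and preserves $\mathcal H=O(\epsilon^{j+1})$. A suitable $\ell_j$ therefore gives (3.6) for $j+1$.

**Step 5: changing the metric.** Given $k$, stop at $j=k+2$. The surface $\Sigma^0$ closes up when $\epsilon^{-1}\oint ds/\ell$ is congruent modulo $2\pi$ to $0$ or to $\pi$, according to the monodromy. By continuity this happens for a sequence $\epsilon\to0$.

Put $\sigma=(\epsilon^2+|y|^2)^{1/2}$. At scale $\epsilon$, the surface is close to Scherk's surface, so it contains handles. Farther out, it consists of four graphs of height $O(\epsilon)$ over the original half-sheets. It is therefore embedded, has bounded geometry at scale $\sigma$, and has a tubular neighbourhood of width $c\sigma$. It converges to the original sheets as a varifold, and smoothly away from $\gamma$.

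The polynomial and rapid parts of each vanishing Taylor coefficient of (3.4) vanish separately. Thus $F$ vanishes to order $k$ at $\varrho=\epsilon=0$, and $\epsilon^{-k-2}\mathcal R$ is uniformly rapid. Together with (3.6) on the compact part of $M$, this gives
$$|\nabla^iH|\le C\epsilon\,\sigma^{k-i}\qquad(0\le i\le k).$$
Let $d$ be the signed distance to $\Sigma^0$, and extend $H$ constantly along normals. Let $\varphi$ be $-\frac12Hd$, cut off at $|d|\sim c\sigma$. Then $H+2\partial_\nu\varphi=0$, so $\Sigma^0$ is minimal for $g_\epsilon=e^{2\varphi}g$. Also $\|\varphi\|_{C^k}\le C\epsilon$.

**Step 6: third sheets.** Around each triple point fix a small ball $B$ in which the third sheet $P$ is a strictly stable disc. Choose the tube so thin that it meets $P$ only in $\frac14B$.

By the implicit function theorem, the $g_\epsilon$-minimal graphs over $P$ with small constant boundary values form a foliation. By Sard's theorem, there is a leaf $P_\epsilon$ with boundary value less than $\epsilon$ in size that is transverse to the tower. Interpolate between $P_\epsilon$ and $P$ in $B\setminus\frac12B$, and apply Lemma 2.1(b) near that annulus, which lies outside the tube. The loss of derivatives is harmless because $k$ is arbitrary. This proves (a).

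For (b), note that $\cosh(A+A')\le e^{A'}\cosh A$ for $A,A'\ge0$. Hence the section $\psi=\pi$ of (3.2) satisfies
$$|Y_2|\ge|Y_1|\tan\alpha+2\sin\alpha\,\log\cot\alpha.\tag{3.7}$$
Choose $s_*$ with $\phi(s_*)\equiv\pi$, as close as possible to the point $P_\epsilon\cap\gamma$. Its distance from that point is at most $(\pi+o(1))\epsilon\ell$. If $B$ is small, the arc $\{s=s_*\}$ of the new third sheet satisfies
$$|Y_2|\le\mu'|Y_1|+\pi|\kappa|+o(1)\qquad\text{for some }\mu'<\tan\alpha .$$
For bounded $Y$ this arc misses the tower, by (3.1) and (3.7). For large $Y$ it misses the tower because the wings satisfy $|Y_2|\ge|Y_1|\tan\alpha-C$.

The arc divides the disc into two parts. The boundary of each part contains exactly two endpoints of double arcs, and these must be joined to each other. ∎

**Corollary 3.2.** *Let $(X,g)$ be in general position in an open set $O$, with $D(X)\cap O$ compact. Suppose that $X^{-1}(O)$ has a locally constant colouring with finitely many colours, such that no triple point has three sheets of the same colour. Then finitely many applications of Proposition 3.1 inside $O$ make the surface embedded in $O$.*

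*Proof.* The double curves whose two sheets have the same colour are closed. They are embedded and pairwise disjoint, since two such arcs through a triple point would give its three sheets the same colour.

Replace these curves by towers. The colouring extends to the towers, general position is preserved, and each colour is now embedded. Merge two colours. There is still no triple point of a single colour, so we can repeat the step until one embedded colour remains. ∎

## 4. Twelve minimal graphs

### A loop of line arrangements

Let $I=\{\pm1,\dots,\pm6\}$ and $\lambda_{\pm i}=\pm10^{-i}$. A vector $h\in\mathbb R^I$ determines twelve lines $z=\lambda_i\xi+h_i$ in the $(\xi,z)$-plane. Three given lines are concurrent exactly when $h$ lies on a certain hyperplane, which we call a *wall*.

Define the *sweep* to be the family of lines
$$z=\pm10^{-i}(\xi-10^{-i})+\sigma c_i10^{-2i},\qquad -1\le\sigma\le1,$$
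with $c_i=\frac14$ for the moment. For $0<i<j$, a line $\pm i$ meets a line $\pm j$ where $|10^i\xi-1|<\frac12$. These intervals are disjoint for different $i$. So the only possible concurrences are among the lines $i,-i,\pm j$ with $i<j$.

Each of these occurs exactly once, transversally, at $\sigma=\pm4/(10^{j-i}+1)$. Perturb the $c_i$ slightly so that the thirty times are distinct.

Extend the sweep to a smooth loop $h:\mathbb R/\mathbb Z\to\mathbb R^I$ with these properties:

- **(h1)** Near $0$ we have $h(\tau)=\tau^2h^0$, where $h^0$ lies on no wall.
- **(h2)** For $\tau\notin\mathbb Z$, the loop meets the walls transversally and one at a time. Whenever the lines $i,j,k$ are concurrent, $h_i=h_j=h_k$.
- **(h3)** On $[\frac13,\frac23]$ the loop is the sweep, up to translation in $\xi$.

To obtain the second part of (h2), add a suitable function of $\tau$ times $\lambda$. This translates the arrangement and does not affect the wall crossings.

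For distinct $i,j,k$, the line spanned by $(h_i-h_j,h_i-h_k)$ stays away from the line spanned by $(\lambda_i-\lambda_j,\lambda_i-\lambda_k)$. Near the zeros of the first vector this follows from (h1) and transversality, and elsewhere from compactness. Consequently there is $c>0$ such that
$$\sum_{l=j,k}\big|\eta\,(h_i-h_l)(\tau)+\xi\,(\Lambda_i-\Lambda_l)\big|\ge c|\xi|\tag{4.1}$$
for all real $\tau,\eta,\xi$ and all $\Lambda$ close to $\lambda$.

### Formal solutions vanishing on $Z$

Let $G=O(p)\times O(q)$.

**Lemma 4.1.** *For every $\lambda$, the Euclidean minimal surface equation has a $G$-invariant formal power series solution $\lambda Q+\cdots$ that is divisible by $Q$.*

*Proof.* The term of degree $2n\ge4$ must solve $\Delta u_{2n}=f$, where $f$ is an invariant polynomial determined by the earlier terms. On homogeneous polynomials in $a^2,b^2$ the Laplacian is surjective. Its kernel in degree $2n$ is spanned by
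$$Y_n=\sum_{j=0}^n\frac{(-1)^j\,a^{2(n-j)}b^{2j}}{(n-j)!\,(p/2)_{n-j}\ j!\,(q/2)_j},$$
where $(\cdot)_j$ is the rising factorial.

If $p=q$, choose every term odd under the interchange of $a$ and $b$. It is then divisible by $Q$.

If $p=2$ and $q$ is odd, it suffices to show that $Y_n$ does not vanish on $Z\setminus\{0\}$ for $n\ge2$, since we can then add a multiple of $Y_n$ to $u_{2n}$. The value of $Y_n$ at $a^2=2$, $b^2=q$ is a nonzero multiple of
$$S=\sum_{j=0}^n(-1)^jT_jU_j,\qquad T_j=\binom nj^2j!,\qquad U_j=\prod_{i=0}^{j-1}\frac q{q+2i}.$$
Let $\nu$ be the $2$-adic valuation. Each $U_j$ is a $2$-adic unit. If $n$ is even, then $T_j$ is even for $j\ge1$, so $S\neq0$.

Let $n=2k+1$ with $k\ge1$. Group the terms $2i$ and $2i+1$ into
$$B_i=T_{2i}U_{2i}\,\frac{(2i+1)(q+4i)-(n-2i)^2q}{(2i+1)(q+4i)}.$$
The numerator is congruent to $2i(q+2)$ modulo $8$. For $1\le i\le k$,
$$\nu(T_{2i})=i+2\nu\big(k(k-1)\cdots(k-i+1)\big)-\nu(i!)\ \ge\ 2\nu(k)+i-\nu(i),$$
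with equality for $i=1$. Hence $\nu(B_1)=2\nu(k)+2$, and $\nu(B_i)\ge2\nu(k)+3$ for $i\ge2$. Finally, $B_0=-4k(k+1)$ has a different valuation from $B_1$. So one term has strictly least valuation, and $S\ne0$. ∎

### The initial configuration

In the quadrant $\{a,b>0\}$, the cone $Z$ is a ray. Choose orthonormal linear coordinates $(x,t)$ in which the ray is $\{x=0,\ t>0\}$ and $Q$ has the sign of $x$. Then $|Q|$ is comparable to $|x||y|$, and
$$\theta:=\partial_xQ(0,t)$$
is a positive multiple of $t$.

On each component of $(0,\infty)\setminus K$, choose a decreasing diffeomorphism $\tau(t)$ onto $\mathbb R$. Choose a smooth function $\eta>0$ on $(0,\infty)\setminus K$ such that $\eta(t)h(\tau(t))$, extended by zero to $\mathbb R$, is smooth and vanishes to infinite order on $K$. A locally finite sum of bump functions with sufficiently small coefficients has this property.

**Proposition 4.2.** *Near the origin there are smooth $G$-invariant functions $u_i=\lambda_iQ+O(|y|^3)$, $i\in I$, with $u_i=\eta h_i(\tau)$ on $Z$, whose graphs are all minimal for one smooth metric $g_0$. This metric has the form (2.1), built from the Euclidean metric and invariant functions. It is Euclidean to infinite order along $Z\times\mathbb R$.*

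*Proof.* By Lemma 4.1 and Borel's lemma, there is a smooth function $\bar u_i=Q\,\bar\Lambda_i(a^2,b^2)$, with $\bar\Lambda_i(0)=\lambda_i$, whose graph has mean curvature vanishing to infinite order at $0$.

Along the ray, solve the reduced minimal surface equation formally for
$$\bar u_i+\sum_{k\ge0}w_k(t)x^k,\qquad w_0=\eta h_i(\tau),\quad w_1=0 .$$
The coefficient of $\partial_x^2$ in the equation does not vanish, so the $w_k$ are determined recursively. The coefficients in the recursion grow at most like powers of $1/t$, and the error of $\bar u_i$ vanishes to infinite order. Therefore every $w_k$ vanishes to infinite order at $t=0$.

Extend the $w_k$ by zero to $t<0$. Borel's lemma gives a smooth function $w(x,t)$ with this expansion, and $w$ vanishes to infinite order at the origin. Let $\chi$ be a cutoff, homogeneous of degree zero, that equals $1$ near the ray and is supported in a narrow sector. Then $u_i=\bar u_i+\chi w$ is smooth near $0\in\mathbb R^m$, and its mean curvature $H_i$ vanishes to infinite order along $Z$. Also
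$$u_i=\chi\eta h_i(\tau)+Q\Lambda_i,\qquad\Lambda_i\to\lambda_i\ \text{ as }y\to0.\tag{4.2}$$

We apply Lemma 2.1(a) with $f_i=z-u_i$. On the $i$-th graph, $P_i=\prod_{j\ne i}(u_i-u_j)$. At a given point write $P_i=FF_1$, where $F$ is a factor of least absolute value. By (4.1) and (4.2), $|F_1|\ge c|Q|^{10}$. Moreover $|\nabla F|\ge c|y|\ge c|Q|$. The identity $F_1^2\nabla F=F_1\nabla P_i-P_i\nabla F_1$ now gives
$$W_i\ge c|Q|^{42}.$$
Since $|Q|\ge c\operatorname{dist}(y,Z)^2$, the quotient $H_i/W_i$ extends smoothly across $Z$ and vanishes there to infinite order. Take $\phi_i$ independent of $z$ and shrink the neighbourhood. ∎

Where $a,b>0$, the metric has the form $g_0=g_3+A^2g_{S^{p-1}}+B^2g_{S^{q-1}}$, with $g_3$ a metric in the variables $(a,b,z)$. An invariant hypersurface is minimal exactly when its profile surface is minimal for
$$\hat g=A^{p-1}B^{q-1}g_3 .$$
Keeping $A$ and $B$ fixed, every compactly supported surgery on the profile and on $\hat g$ lifts to $\mathbb R^{m+1}$. We now work in this three-dimensional quotient.

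The profiles form twelve *sheets* $z=u_i(x,t)$. On $\{x=0\}$ the metric $\hat g$ is conformal to the Euclidean metric, and
$$\partial_xu_i=\theta\Lambda_i,\qquad\partial_tu_i=O(t^k)\ \text{ for every }k.\tag{4.3}$$
By (4.2), sheets $i$ and $j$ meet transversally along a single curve, which is a graph over $t$. We call it the *strand* $(i,j)$.

By (4.1), three sheets can meet only on $\{x=0\}$. For $t\notin K$ there are therefore just two kinds of bad points:

- Triple points in general position, at the wall crossings in (h2).
- Isolated *twelvefold points*, where $\tau\in\mathbb Z$. At these points the tangent planes are exactly $z=\theta\Lambda_ix$.

## 5. The switch

### Nearly horizontal trinoids

We need some asymptotics for the classical minimal spheres with three catenoidal ends. Write $\zeta=x+it$.

**Lemma 5.1.** *Let $\mu_0,\mu_1,\mu_2$ be distinct, with $(\mu_1-\mu_0)(\mu_2-\mu_0)>0$. As $\theta\to0$ and $M_j\to\mu_j$, there are connected models $T_\theta$ with three ends, parallel to the planes $z=\theta M_jx$, with the following properties.*

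1. *Two closed curves, the* waists, *cut $T_\theta$ into three graphs $z=\theta f_j(\zeta)$. The domain of $f_1$ omits a disc shrinking to $0$, that of $f_2$ omits a disc shrinking to $1$, and that of $f_0$ omits both.*
2. *After translation and dilation by $1/\theta$, a neighbourhood of either waist converges smoothly to a catenoid with vertical axis.*
3. *Each $\nabla f_j$ converges uniformly outside any neighbourhood of the points omitted in the limit. The limit of $\nabla f_1$ is $\nabla\big(\mu_1x+(\mu_0-\mu_2)\log|\zeta|\big)$.*
4. *For $j\ne k$, $|f_j-f_k|\to\infty$ locally uniformly on $\mathbb C\setminus\{0,1\}$.*

*Proof.* Define small angles by $\tan2\alpha_j=\theta M_j$. Put $w_1=0$, $w_2=1$, and
$$b_1=\frac{\sin(\alpha_2-\alpha_0)}{\cos(\alpha_1-\alpha_2)},\qquad b_2=\frac{\sin(\alpha_0-\alpha_1)}{\cos(\alpha_1-\alpha_2)}.$$
These numbers have size comparable to $\theta$ and have opposite signs. Use the Weierstrass representation
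$$(x,t,z)=\operatorname{Re}\int\big(s_1^2-s_2^2,\ -i(s_1^2+s_2^2),\ 2s_1s_2\big)\,dw$$
with
$$(s_1,s_2)=(\cos\alpha_0,\sin\alpha_0)+\sum_{j=1}^2\frac{b_j\,(-\sin\alpha_j,\cos\alpha_j)}{w-w_j}.$$

The choice of the $b_j$ makes the residues of $s_1^2+s_2^2$ vanish. The other residues are real, so there are no periods. Set $E_j(w)=(\cos2\alpha_j\operatorname{Re}w,\ \operatorname{Im}w,\ \sin2\alpha_j\operatorname{Re}w)$. Integration gives
$$(x,t,z)=E_0(w)+\sum_{j=1}^2\Big[E_j\Big(\frac{b_j^2}{\bar w-w_j}\Big)+R_j\log|w-w_j|\Big],\tag{5.1}$$
where $R_j=(O(\theta^2),\,0,\,2b_j+O(\theta^3))$. The three ends are thus embedded and have the required directions.

The Gauss map $\mathsf g=s_2/s_1$ is a quotient of polynomials of degree at most two. In the coordinate $\omega=(w-w_j)/b_j$ it converges to $1/\omega$, for both values of $j$. So it has degree exactly two, the functions $s_1,s_2$ have no common zero, and (5.1) is an immersion. In the same coordinate, (5.1) divided by $b_j$ converges after translation to the catenoid $(\omega+1/\bar\omega,\ 2\log|\omega|)$. This proves 2.

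Since the degree is two, $\{|\mathsf g|=1\}$ consists of the two curves near $|\omega|=1$. We take these as the waists. On each complementary region the projection to the $\zeta$-plane is a local diffeomorphism. It has degree one at the end, and near a waist it covers the outside of a convex curve. Counting preimages by degree proves 1.

On the region containing $\infty$ we have $\zeta=w+O(\theta+\theta^2|\zeta|)$. On the region containing $w_j$ we have $\zeta=w_j+b_j^2/(\bar w-w_j)+O(\theta+\theta^2|\zeta|)$. Substituting in $z_x-iz_t=2\mathsf g/(1-|\mathsf g|^2)$ proves 3.

By (5.1), the three heights over a compact subset of $\mathbb C\setminus\{0,1\}$ are $O(\theta)$ and $4b_j\log|b_j|+O(\theta)$ for $j=1,2$. This proves 4.

It remains to check the condition on Jacobi fields. Montiel and Ros [13] proved that if all branch values of the Gauss map lie on a great circle, then every bounded Jacobi field has the form $n\cdot e$. This applies here, since there are only two branch values. If $n\cdot e$ tends to zero at all three ends, then $e$ is parallel to $\partial_t$. On a catenoidal end, $n\cdot\partial_t$ decays like $r^{-1}$ and no faster. So $T_\theta$ is a model. ∎

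### Two catenoids

The catenoid is a model, because its bounded Jacobi fields also have the form $n\cdot e$.

**Lemma 5.2.** *For small $\vartheta>0$ there are transverse catenoids $C,C'$, with ends parallel to $z=t\tan\vartheta$ and $z=-t\tan\vartheta$ respectively, with the following property. The intersection arc of the two upper ends on which $x\to\pm\infty$ is connected, within $C\cap C'$, to the intersection arc of the two lower ends on which $x\to\mp\infty$.*

*Proof.* Put $s=z\cos\vartheta-t\sin\vartheta$, $s'=z\cos\vartheta+t\sin\vartheta$, and $\Phi(s)=s^2+\cosh^2s$. Take
$$C=\{(x-\tfrac12)^2+t^2+z^2=\Phi(s)\},\qquad C'=\{(x+\tfrac12)^2+t^2+z^2=\Phi(s')\}.$$
On $C\cap C'$ we have $2x=\Phi(s')-\Phi(s)$. Also $t\ne0$ there: otherwise $s=s'$, $x=0$, and $z^2+\frac14=\Phi(s)\ge1+2s^2\ge1+z^2$.

If $\min(|s|,|s'|)\le1$, then $|t|<2$, and so $|s-s'|<1$. Hence the part of $C\cap C'$ where $ss'<0$ and $\min(|s|,|s'|)>1$ is open and closed. It contains the four unbounded arcs along which an upper end meets a lower end.

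The rest of $C\cap C'$ splits into two closed parts according to the sign of $t$, which is the sign of $s'-s$. On the upper ends $x$ has the sign of $t$, and on the lower ends it has the opposite sign. Each part therefore has exactly two unbounded arcs, paired as stated.

A small generic translation of $C'$ makes the intersection transverse and preserves this separation. The two unbounded arcs in each part must then be connected. ∎

### Turning two strands back

**Proposition 5.3.** *Let $o$ be a twelvefold point with $t$ sufficiently small, and let $k\ne l$ belong to $\{1,\dots,6\}$. A small surgery at $o$, supported in a ball $B$, produces a surface with the following properties in $B$.*

1. *It is in general position.*
2. *In a smaller ball $B'$ it is a union of two embedded annuli. Outside $B'$, after cutting along eight closed curves that avoid all self-intersections, it is a union of twelve embedded pieces. These continue the twelve sheets and carry their labels. The annuli join piece $k$ to piece $-l$, and piece $-k$ to piece $l$.*
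3. *The strands $(k,-k)$ and $(l,-l)$ entering $B$ from smaller $t$ are joined to each other, and so are those entering from larger $t$. No other double arcs between pieces with opposite labels reach $B'$. The other strands $(i,-i)$ pass through $B$.*

*Proof.* **Step 1: four trinoids.** Let $i_1,\dots,i_4$ be the remaining positive indices. Apply Lemma 5.1, with the exact slopes $\theta\Lambda_i$ at $o$, to the ordered triples of sheets
$$(-i_1,k,i_2),\quad(i_1,-k,-i_2),\quad(-i_3,l,i_4),\quad(i_3,-l,-i_4).$$
From now on, index the twelve graph functions by their sheets. Thus $f_{\pm k}$ and $f_{\pm l}$ are the functions called $f_1$ in Lemma 5.1.

Let $\beta=10^{-7}$. Set $\Gamma_j=-i\beta$ for $j=k,-l$, and $\Gamma_j=i\beta$ for $j=-k,l$. By Lemma 5.1(3), each of these four graphs has a point of nonzero curvature where $(\partial_x-i\partial_t)f_j=\Gamma_j$. Mark this point and translate it to the origin.

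We may also dilate each trinoid about the origin by any nonzero real factor. The limits of the four functions as $\theta\to0$ are then
$$f_j^0=\lambda_jx+c_j\log\Big|1+\frac{(\Gamma_j-\lambda_j)\zeta}{c_j}\Big|,\qquad\partial_x^2f_j^0(0)=-\frac{\lambda_j^2-\beta^2}{c_j},\tag{5.2}$$
where the constants $c_j\ne0$ are at our disposal. First take $c_j=\operatorname{sign}j$, so that $f^0_{-j}=-f^0_j$.

We claim that $\{f_j^0=0\}$ is a single regular curve running from $t=-\infty$ to $t=+\infty$. A translation and a real dilation transform it into the level set of
$$F(\omega)=\operatorname{Re}\omega+\log|\omega|$$
through $\omega_0=-1/(1\pm i\delta)$, where $\delta=\beta/|\lambda_j|\in(0,1)$. The level is
$$F_0=-\frac1{1+\delta^2}-\frac12\log(1+\delta^2)>-1 ,$$
whereas the only critical value of $F$ is $-1$.

In polar coordinates, the level set is $\cos\varphi=(F_0-\log r)/r$. The right side always exceeds $-1$, because $\log r-r\le-1$. It is at most $1$ exactly when $r+\log r\ge F_0$, which defines a half-line of radii. This proves the claim.

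It follows that the unbounded intersection curves of the graphs $(k,-k)$ and of the graphs $(-l,l)$ both pass through the origin. Orient them from $t=-\infty$ to $t=+\infty$. The function $f_k-f_{-k}$ is positive on the right of the first curve, while $f_{-l}-f_l$ is positive on the left of the second. Both functions have gradient $(0,2\beta)$ at the origin. Therefore:

$$\textit{the two curves pass through the origin along the $x$-axis, in opposite directions.}\tag{5.3}$$

By Lemma 5.1(3), these conclusions persist for small $\theta$ and for small changes of the $c_j$. In the limit, the two waists of the $j$-th trinoid have the same $t$-coordinate, which is a nonzero multiple of $c_j$. Perturb the $c_j$ so that the eight waists lie over distinct nonzero points of the plane.

Near a waist, at scale $\theta$, we see a catenoid and at most ten other sheets, which are almost horizontal planes. One of eleven fixed parallels of the catenoid avoids all of these sheets. Cut along such a parallel near each waist. The twelve resulting pieces are embedded, since they differ from the graphs only inside embedded necks.

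Now fix $\theta$. Insert the four trinoids at $o$ by Lemma 2.2, using the marked points. The eight curves, the twelve embedded pieces and property (5.3) all persist. By Lemma 2.2(3), the two curves in (5.3) continue as the strands $(k,-k)$ and $(l,-l)$.

**Step 2: two catenoids.** By Lemma 5.1(4), exactly four sheets now pass through $o$. Sheets $k$ and $-l$ have tangent plane $z=\theta\beta t$. Sheets $-k$ and $l$ have tangent plane $z=-\theta\beta t$.

For each tangent pair, the difference of the second fundamental forms is trace-free. By (5.2) it is nonzero on $\partial_x$, so it is nondegenerate. The two sheets of a pair are therefore transverse near $o$ except at $o$. Their intersection curves are not tangent to the $x$-axis, while sheets from different pairs meet along curves tangent to that axis. So there are no other triple points nearby, and $o$ is again an isolated bad point.

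Apply Lemma 2.2 in a much smaller ball, with the catenoids of Lemma 5.2. Attach their upper ends to sheets $k,-k$ and their lower ends to sheets $-l,l$. Let $B'$ be the ball $B_{R\epsilon}$ of this insertion.

Each half of the strand $(k,-k)$ is now joined to the half of the strand $(l,-l)$ on the opposite side of $o$. By (5.3), incoming halves are joined to each other, and so are outgoing halves.

**Step 3: general position.** Apply Lemma 2.3 in $B$. All the properties just obtained persist under small perturbations. A strand $(i,-i)$ with $i\ne k,l$ can neither cross the eight curves nor enter $B'$. It keeps its labels, so it leaves $B$ at the only other boundary point with these labels. ∎

## 6. Proof of Theorem 2

Start from the twelve sheets of Section 4, and work in the region $t<t_1$ for a small $t_1$. We perform three rounds of surgery over each component of $(0,\infty)\setminus K$ in this region. If a component contains $t_1$, we use only sufficiently large values of $\tau$ there. The first few periods of that component are left incomplete, and we choose the final ball $U$ small enough to exclude them.

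**Round 1: switches.** At the twelvefold point $\tau=n$, apply Proposition 5.3 with $\{k,l\}=\{1,2\}$, $\{3,4\}$ or $\{5,6\}$, according to $n$ modulo $3$. The surface is now in general position for $t\notin K$.

Call a double curve *principal* if it contains an arc along which pieces with opposite labels meet. A principal curve either lies inside one switch, or is a loop that turns back at switches $n$ and $n+3$. In both cases it is closed.

The principal curves are embedded and pairwise disjoint. Indeed, there are no triple points in the balls $B'$. Elsewhere the three sheets at a triple point have distinct labels, so at most one pair of them has opposite labels.

**Round 2: towers along the principal curves.** Apply Proposition 3.1 to every principal curve. Use disjoint neighbourhoods that avoid the eight cutting curves of each switch.

Consider a sweep, $\tau\in[n+\frac13,n+\frac23]$. Its triple points involve sheets $i,-i,\pm j$ with $0<i<j$, and they lie on the principal strands $(i,-i)$. By (4.3), the quantities in Proposition 3.1(b) satisfy
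$$\alpha=(1+o(1))\,\theta\lambda_i,\qquad|\mu|=(1+o(1))\,\theta\lambda_j,\qquad\kappa=o(\theta)$$
as $t\to0$. The three strands at such a point are almost parallel to the $t$-axis. So (3.1) holds if $t_1$ is small, and the two strands on sheet $\pm j$ turn back on both sides of the triple point.

Each of the sixty non-principal strands passes through exactly one triple point of the sweep. After this round, the sweep therefore contains no triple points, and no double curve crosses it.

The self-intersection set is now a disjoint union of compact sets $D_n$. The set $D_n$ consists of the self-intersections between the two sweeps adjacent to switch $n$, the arcs attached to them inside those sweeps, and the closed loops in one of the two sweeps. Choose pairwise disjoint neighbourhoods $O_n$ of the $D_n$, such that $O_n$ avoids all other switches and the eight cutting curves of switch $n$.

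**Round 3: the remaining intersections.** Over $O_n$, give pieces $i$ and $-i$ the colour $|i|$, and identify the two colours $k,l$ used in switch $n$. This colouring extends over the two annuli in $B'$ and over the towers of Round 2. It is locally constant.

A triple point of one colour would have three distinct labels among $\pm k,\pm l$. Two of them would be opposite, so the point would have lain on a principal curve. Round 2 removed all such points. Corollary 3.2 therefore makes the surface embedded in $O_n$.

**Passing to the limit.** There are countably many surgeries, and each depends on finitely many earlier ones. List them in one sequence compatible with these dependencies. Choose their supports close enough to the sets where they are performed that the lifted supports are locally finite away from $S_K$.

Let $d_j>0$ be the distance from $S_K$ to the neighbourhood chosen for the $j$-th surgery. Make that surgery so small that the lifted metrics $g_j$ and the lifted Euclidean varifolds $V_j$ satisfy
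$$\|g_j-g_{j-1}\|_{C^j}\le 2^{-j}\delta_0,\qquad\mathbf d(V_j,V_{j-1})\le2^{-j}d_j^{\,m+2},\tag{6.1}$$
where $\delta_0$ is small enough to preserve positive definiteness.

The metrics converge in $C^\infty$ to a smooth metric $g$. Every surgery is supported away from $0$, so $g$ is Euclidean to infinite order there. Away from $S_K$ the sequence of hypersurfaces is locally eventually constant. Its limit is a properly embedded $g$-minimal hypersurface $\Sigma\subset U\setminus S_K$.

Each finite stage is a smooth immersed $g_j$-minimal hypersurface in all of $U$. By (6.1), the corresponding varifolds converge to a varifold of finite mass that is stationary for $g$. By the monotonicity formula, this limit gives no mass to the $\mathcal H^m$-null set $S_K$. Hence it equals $|\Sigma|$. This proves assertion 1.

**Tangent cones.** Fix a point of $S_K\cap U$ and a compactly supported Lipschitz test function on the Grassmann bundle. Rescale the test function to radius $r$ about the point. Only surgeries with $d_j\le Cr$ affect its integral, and by (6.1) their total effect is $O(r^{m+1})$.

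So $|\Sigma|$ has the same tangent cone there as the union of the twelve original graphs. At $0$ this is the horizontal hyperplane with multiplicity $12$, which proves assertion 2. At the other points of $S_K$ it is a union of twelve distinct hyperplanes. The density is $12$ on $S_K$ and $1$ on $\Sigma$, so the singular set is exactly $S_K\cap U$.

**Topology.** Every neighbourhood $U'$ of $0$ contains the lifts of infinitely many of the sets $O_n$, because $0$ lies in the closure of $(0,\infty)\setminus K$. The last tower inserted in $O_n$ is never modified. It contains a handle, and hence two simple closed curves $A_n,B_n$ that meet transversally in one point. For $m=2$ this gives infinite genus.

In general, lift $A_n$ to a curve in a slice of the $G$-action, and lift $B_n$ to the compact hypersurface $G\cdot B_n$ of $\Sigma$. The modulo $2$ intersection matrix of these two families is the identity. So the classes of the lifted curves $A_n$ are linearly independent in $H_1(\Sigma\cap U';\mathbb Z_2)$. This proves assertion 3 and completes the proof of Theorems 1 and 2. ∎
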